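\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ds}{d^{\mathrm{sym}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{H\"older stability for the hyperbolic Dirichlet-to-Neumann map\\ on non-trapping manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the wave equation on a compact manifold with boundary, with a Riemannian metric $g$, a complex covector field $b$ and a complex potential $q$. We prove that if $g$ is non-trapping, then the hyperbolic Dirichlet-to-Neumann map determines $(g,b,q)$, modulo gauge, with conditional H\"older stability of every exponent $\mu<1$. The observation time only has to exceed the length of the longest geodesic, and the data may be measured in an arbitrarily weak Sobolev operator norm. Conjugate points and non-convex boundaries are allowed, and there is no genericity or closeness assumption. Examples show that the exponent and the time cannot be improved in general, and that with trapping every H\"older estimate may fail.
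\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a compact connected smooth manifold of dimension $n\ge2$ with non-empty boundary. We study how stably the coefficients of a wave equation in $M$ can be recovered from measurements on $\partial M$.

A \emph{triple} $(g,b,q)$ consists of a Riemannian metric, a complex covector field and a complex function on $M$. We identify it with the operator
\[
P=-\frac1{\sqrt{\det g}}(\partial_j-ib_j)\,g^{jk}\sqrt{\det g}\,(\partial_k-ib_k)+q ,
\]
and write $\|P-\tilde P\|_{C^m}=\|g-\tilde g\|_{C^m(M)}+\|b-\tilde b\|_{C^m(M)}+\|q-\tilde q\|_{C^m(M)}$. Put $\Sigma=(0,T)\times\partial M$, and let $u$ solve
\begin{equation}\label{ibvp}
(\partial_t^2+P)u=0\ \text{ in }(0,T)\times M,\qquad u=\partial_tu=0\ \text{ at }t=0,\qquad u|_\Sigma=f .
\end{equation}
With $\nu$ the outer unit normal, the Dirichlet-to-Neumann (DN) map is
\[
\Lambda_Pf=\mathcal Nu|_\Sigma,\qquad \mathcal Nu=\partial_\nu u-ib(\nu)u .
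\]
It does not change under the \emph{gauge transformations}
\begin{equation}\label{gauge}
P\mapsto P_*=\kappa^{-1}(\varphi^*P)\kappa,\qquad\text{that is,}\qquad (g,b,q)\mapsto(\varphi^*g,\ \varphi^*b+i\,d\kappa/\kappa,\ \varphi^*q).
\end{equation}
Here $\varphi$ is a diffeomorphism of $M$ fixing $\partial M$ pointwise, and $\kappa$ is a nowhere vanishing function equal to $1$ on $\partial M$. On a ball, $\kappa=e^{i\theta}$ with $\theta|_{\partial M}=0$, and $i\,d\kappa/\kappa=-d\theta$.

Uniqueness modulo \eqref{gauge} comes from the boundary control method of Belishev and Kurylev \cite{BK}, together with Tataru's unique continuation theorem \cite{Ta}; see \cite{KKL}. Kurylev and Lassas \cite{KL} treated non-self-adjoint operators under the geometric control condition of \cite{BLR}. Without geometric assumptions, the known stability estimates are of double logarithmic type \cite{BILL,FO1}.

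H\"older estimates have mostly been obtained by reduction to boundary rigidity or to the geodesic X-ray transform. Stefanov and Uhlmann \cite{SU} recovered the metric near a generic simple one. Montalto \cite{Mo} recovered the whole triple with some exponent $\mu>0$. He assumed that $b$ and $\tilde b$ are close, and that $g$ and $\tilde g$ are close to a simple metric whose X-ray transform on $2$-tensors is solenoidally injective. For lower order terms or conformal factors on simple manifolds see \cite{BD,LQSY}. Arnaiz and Guillarmou \cite{AG} recovered a potential or a conformal factor when the trapped set is hyperbolic and there are no conjugate points. Filippas and Oksanen \cite{FO2} proved Lipschitz stability for a possibly time dependent potential, for a known metric admitting a foliation by smooth light cones.

For some metrics with conjugate points, \cite{BZ,SUV} show that sound speeds which agree near the boundary are equal once their DN maps are close in the norm $H^1\to L^2$. As explained in \cite{SUV}, this happens because that norm is very strong, so weaker norms are of interest. The X-ray approach has two limitations. Solenoidal injectivity is, to our knowledge, open for simple metrics when $n\ge3$. Also, the X-ray transform is unstable on surfaces with conjugate points \cite{MSU,KRS}.

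In this paper we prove H\"older stability on all non-trapping manifolds, without using the X-ray transform.

\subsection*{Main result}
\addcontentsline{toc}{subsection}{Main result}

Let $L(g)$ be the supremum of the lengths of the geodesic segments contained in $M$; the segments may touch $\partial M$. The metric is \emph{non-trapping} if $L(g)<\infty$. For an integer $r\ge1$, let $\|\cdot\|_r$ be the operator norm $H^r_0(\Sigma)\to H^{-r}(\Sigma)$.

\begin{theorem}\label{main}
Let $\K$ be a set of triples which is compact in $C^2(M)$, and suppose that $L(g)<T$ for all of them. For all integers $m,r\ge1$ and every $0<\mu<1$ there is $k$ such that, for every $A>0$, there is $C>0$ with the following property. Let $P\in\K$, let $\tilde P$ be any triple, and suppose that
\begin{equation}\label{apriori}
g,\ b,\ q,\ \tilde g,\ \tilde g^{-1},\ \tilde b,\ \tilde q\quad\text{are bounded by $A$ in }C^k(M).
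\end{equation}
Then there is a gauge transformation \eqref{gauge} of class $C^{m+1}$ such that
\begin{equation}\label{est}
\|P-\tilde P_*\|_{C^m}\le C\,\|\Lambda_P-\Lambda_{\tilde P}\|_r^{\mu}.
\end{equation}
If $g=\tilde g$, one can take $\varphi=\mathrm{Id}$. If, for all metrics in $\K$, no geodesic segment in $M$ intersects itself, then $k$ depends only on $n,m,r,\mu$.
\end{theorem}

No geometric assumption is made on $\tilde g$. The case $g=\tilde g$ gives H\"older stability for $q$ on every non-trapping manifold, including those on which the X-ray transform is unstable.

The norm used in \cite{Mo} is $\|\cdot\|_*=\|\cdot\|_{H^1_0((0,\epsilon)\times\partial M)\to L^2(\Sigma)}$, with $0<\epsilon\le T$. A partition of unity in time and translation invariance give $\|\Lambda_P-\Lambda_{\tilde P}\|_r\le C\|\Lambda_P-\Lambda_{\tilde P}\|_*$. The geodesics of a simple metric are minimizing, so they do not intersect themselves and $L(g)$ is the diameter. Simplicity is a $C^2$ open condition. Interpolating between $C^0$ and $C^k$, we obtain the following strengthening of \cite[Theorem 1]{Mo}.

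\begin{corollary}
For every $\mu<1$ there is $k=k(n,\mu)$ with the following property. Let $g_0\in C^k$ be any simple metric, let $T>\operatorname{diam}_{g_0}M$ and let $A>0$. There are $\epsilon_0,C>0$ such that \eqref{apriori} and $\|g-g_0\|_{C^0}<\epsilon_0$ imply $\|P-\tilde P_*\|_{C^2}\le C\|\Lambda_P-\Lambda_{\tilde P}\|_*^\mu$ for some gauge transformation.
\end{corollary}

The next result shows the limits of Theorem \ref{main}. In it $g=\tilde g$ and $b=\tilde b=0$.

\begin{theorem}\label{sharp}
The following hold for every $k\ge1$, even if the norm in \eqref{est} is replaced by $\|\cdot\|_*$.
\begin{enumerate}
\item[(a)] Estimate \eqref{est} fails for $\mu=1$, on every smooth $(M,g)$.
\item[(b)] In the Euclidean ball, \eqref{est} fails for every $\mu>0$ if $T<L(g)$.
\item[(c)] There is a smooth surface with strictly convex boundary and trapped geodesics on which \eqref{est} fails for every $T>0$ and every $\mu>0$.
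\end{enumerate}
\end{theorem}

The potentials in (c) are complex. Instability for interior measurements, with the potential in the shadow of an obstacle, was proved in \cite{BLOS}. By \cite{AG}, some trapping is compatible with H\"older stability, and we do not characterize which. We also do not know whether $k$ can be chosen independently of $\K$ when geodesics intersect themselves.

The proof has three parts. First, the boundary control method and exact controllability give uniqueness, both for the problem and for its linearization. Second, we estimate the high frequencies of a perturbation from the waves that it reflects almost straight back. Together with linearized uniqueness, this gives a Lipschitz estimate for the linearization in a negative Sobolev norm. Third, we pass to the nonlinear problem by interpolation.

Several of these ideas are known. Exact controllability is combined with the boundary control method in \cite{KL,LO}, and a linearized version of the method appears in \cite{OYY}. The interpolation argument follows \cite{SU2}. The use of reflections to see high frequencies is classical in seismic imaging \cite{Be,NS}, where one has to exclude pairs of rays that meet twice. Such pairs cannot be excluded here. The main new point is that, close to backscattering, every further meeting of the two rays probes the perturbation at a \emph{strictly lower frequency}. Its contribution is therefore small in a norm of sufficiently negative order.

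\section{Preliminaries}

We call an object \emph{regular} if it is of class $C^l$, with $l$ as large as the argument at hand requires. This is achieved by taking $k$ large. The required $k$ depends only on $n,m,\mu$ and on the Sobolev indices $r,\sigma,s,S$, which are chosen in this order before $k$. All distributions have order bounded in terms of these indices.

The letters $c$ and $C_0$ denote positive constants that depend only on $M,T,\K$ and a fixed atlas. The constants $C$ may also depend on $A$ and on all the indices, but not on the triples. Except in Section \ref{s:sharp}, $P$ belongs to $\K$ and is bounded in $C^k$. Covariant derivatives, divergences and lengths refer to $g$, and $\ds$ is the symmetrized covariant derivative.

\subsection{Extension and controllability}

Let $N$ be the double of $M$ and $O=N\setminus M$. We extend the triples in $\K$ to $N$ by a fixed extension operator, followed by gluing to a fixed triple outside a small neighborhood of $M$. This extension is continuous in every $C^j$ norm.

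The function $L$ is upper semicontinuous on $\K$, so we can fix $T_0$ with $\max_\K L<T_0<T$. Put $\tau=T_0/2$. Then
\begin{equation}\label{gcc}
\text{every unit speed geodesic $\gamma$ of $N$ satisfies $\gamma(t)\in O$ for some $|t|<\tau$.}
\end{equation}
In particular $\dist(\cdot,O)<\tau$ on $N$.

Let $\la\cdot,\cdot\ra$ be the bilinear pairing given by $dV_g$. The transpose $P^t$ has the triple $(g,-b,q)$. Let $\mathcal F=C_0^\infty((0,T_0)\times O)$. We denote by $u^f$ and $v^f$ the solutions on $\R\times N$ of
\[
(\partial_t^2+P)u^f=f,\qquad(\partial_t^2+P^t)v^f=f,\qquad u^f=v^f=0\ \text{ for }t<0 .
\]
For an open set $\Gamma\subset O$, write $N(\Gamma,\ell)=\{\dist(\cdot,\Gamma)<\ell\}$.

We use Tataru's theorem \cite{Ta} in its usual global form (see \cite{KKL}): a solution of $(\partial_t^2+P)y=0$ that vanishes on $(-\ell,\ell)\times\Gamma$ vanishes on $\{|t|+\dist(x,\Gamma)<\ell\}$. It applies to distribution solutions, by mollification in $t$ and elliptic regularity. The next lemma is standard, and it also holds for $P^t$.

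\begin{lemma}\label{control}
(a) Let $\ell\le\tau$. For $f\in C_0^\infty((\tau-\ell,\tau)\times\Gamma)$, the function $u^f(\tau)$ is supported in $N(\Gamma,\ell)$. A distribution that annihilates all these functions vanishes in $N(\Gamma,\ell)$. This part holds for any regular triple on $N$.

(b) There is $\chi\in C_0^\infty(O)$ such that, for $j\ge-1$, the map $F\mapsto u^{\chi F}(\tau)$ is bounded and onto from $L^2((0,\tau);H^j(N))$ to $H^{j+1}(N)$.
\end{lemma}

\begin{proof}
We have $\la u^f(\tau),\psi\ra=\int_0^\tau\la f,y\ra\,dt$, where $(\partial_t^2+P^t)y=0$, $y(\tau)=0$ and $\partial_ty(\tau)=-\psi$. The solution $y$ is odd about $t=\tau$. So (a) follows from finite speed of propagation and Tataru's theorem.

By compactness, \eqref{gcc} holds with $O$ replaced by some open $O'\Subset O$. Take $\chi=1$ on $O'$. Suppose that $\psi\in H^{-j-2}$ and $\chi y\in L^2((0,\tau);H^{-j})$. By oddness, $y$ is microlocally in $H^{-j}$ at the characteristic points over $(0,2\tau)\times O'$. Every null bicharacteristic passes over this set. Propagation of singularities (see \cite[Ch.~3]{Tay} for coefficients of finite smoothness) gives $y\in H^{-j}_{\rm loc}$, and hence $\psi\in H^{-j-1}$. By the closed graph theorem,
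\[
\|\psi\|_{H^{-j-1}}\le C\|\chi y\|_{L^2((0,\tau);H^{-j})}+C\|\psi\|_{H^{-j-2}}.
\]
By (a), $\chi y=0$ implies $\psi=0$. So the last term, which is compact, can be dropped, and (b) follows by duality.
\end{proof}

In particular, the functions $u^f(\tau)$ with $f\in C_0^\infty((0,\tau)\times O)$ are dense in each $H^j(N)$. For $z\in O$ put
\[
\rho_z=\min(\dist(\cdot,z),\tau).
\]

\begin{lemma}\label{separate}
If $\dist(\cdot,O)<\tau$ on $N$, then the functions $\rho_z$, $z\in O$, separate the points of $N$.
\end{lemma}

\begin{proof}
Suppose $\rho_z(x)=\rho_z(x')$ for all $z$. Choose $z_0\in O$ with $0<\dist(z_0,x)<\tau$, and an interior point $z_1\in O$ of a minimizing geodesic from $z_0$ to $x$. Then $\dist(z_0,x')=\dist(z_0,z_1)+\dist(z_1,x')$. So a shortest path from $z_1$ to $x'$ continues the same geodesic, and $x'=x$.
\end{proof}

\subsection{Linearization of the DN map}

We consider differential operators on $N$ with distribution coefficients,
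\[
R=-R_2^{ij}\nabla_i\nabla_j+R_1^i\nabla_i+R_0 .
\]
Let $\|R\|_{-s}$ be the sum of the $H^{-s}(N)$ norms of $R_0,R_1,R_2$. We say that $R$ is supported in $M$ if its coefficients are.

The infinitesimal gauge transformations are the commutators $[P,X]$, where $X=w\cdot\nabla+\vartheta$ is of first order. The coefficients of $[P,X]$ are
\begin{equation}\label{comm}
[P,X]_2=2\ds w,\qquad[P,X]_1=-2\nabla\vartheta+\mathcal L_1w,\qquad[P,X]_0=\mathcal L_0(w,\vartheta),
\end{equation}
where $\mathcal L_0,\mathcal L_1$ are differential operators of order at most two. Let $\mathcal X$ be the set of those $X$ whose coefficients are in $C_0^\infty(M\setminus\partial M)$.

Put $\sigma=r+3$. For $R$ supported in $M$, define
\[
\D_P(R)=\sup\Big|\int_I\la Ru(t),v(t)\ra\,dt\Big| .
\]
The supremum is over intervals $I=[t',t'']$ of length at most $T_0$ and regular functions $u,v$ on $I\times N$, of $C^\sigma$ norm at most $1$, whose restrictions to $I\times M$ satisfy
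\[
(\partial_t^2+P)u=0,\qquad u=0\text{ near }t=t',\qquad(\partial_t^2+P^t)v=0,\qquad v=0\text{ near }t=t''.
\]
For any regular $u,v$ and any $X$,
\begin{equation}\label{parts}
\la[P,X]u,v\ra=\partial_t\big(\la X\partial_tu,v\ra-\la Xu,\partial_tv\ra\big)+\la Xu,(\partial_t^2+P^t)v\ra-\la X(\partial_t^2+P)u,v\ra .
\end{equation}
Hence $\D_P(R-[P,X])=\D_P(R)$ for $X\in\mathcal X$.

Given a second triple $\tilde P$ on $M$, define an operator $R$ by
\begin{equation}\label{R}
\la R\phi,\psi\ra=\int_M(\tilde P\phi-P\phi)\psi\,dV_g+\int_{\partial M}(\tilde{\mathcal N}\phi-\mathcal N\phi)\psi\,dS_g .
\end{equation}
It is supported in $M$, and its coefficients are in $H^{-1}(N)$.

\begin{lemma}\label{green}
For the operator \eqref{R}, $\D_P(R)\le C\big(\|\Lambda_P-\Lambda_{\tilde P}\|_r+\|P-\tilde P\|_{C^1}^2\big)$.
\end{lemma}

\begin{proof}
Let $I,u,v$ be as above, with $I$ translated to the middle of $(0,T)$. Extend $f=u|_{I\times\partial M}$ by zero before $I$, and $f'=v|_{I\times\partial M}$ by zero after $I$. Extend them on the other side to elements of $H_0^r(\Sigma)$ of bounded norm. Let $\tilde u$ solve \eqref{ibvp} for $\tilde P$.

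On $I\times M$, the difference $y=\tilde u-u$ has zero Dirichlet and initial data, and $(\partial_t^2+P)y=-(\tilde P-P)\tilde u$. Green's formula and causality give
\[
\int_\Sigma(\Lambda_{\tilde P}f-\Lambda_Pf)f'\,dS_g\,dt=\int_I\la R\tilde u,v\ra\,dt .
\]
We also have $(\partial_t^2+\tilde P)y=-(\tilde P-P)u$. The energy estimates for $y$ and $\partial_ty$, with elliptic regularity, give $\|y\|_{L^2(I;H^2(M))}\le C\|P-\tilde P\|_{C^1}$. So replacing $\tilde u$ by $u$ in the last integral costs at most $C\|P-\tilde P\|^2_{C^1}$.
\end{proof}

\section{Uniqueness}

\subsection{The nonlinear problem}

The following proposition is a version of the uniqueness theorem of \cite{KL}. We prove it because we need it with finite smoothness, for the time $T$, and with no hypothesis on $\tilde g$.

\begin{prop}\label{unique}
Let $P\in\K$ and $\tilde P$ be regular, and let $\Lambda_P=\Lambda_{\tilde P}$. Then $P=\tilde P_*$ for a regular gauge transformation.
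\end{prop}

\begin{proof}
We use boundary determination \cite[Theorem 2]{Mo}, which is local and needs no geometric assumption. It says that, after a regular gauge transformation, the two triples agree on $\partial M$ to any prescribed order, provided $k$ is large. Thus $\tilde P$, extended by $P$ in $O$, is regular on $N$. Objects associated with it carry a tilde.

Let $f\in\mathcal F$. Glue $u^f|_O$ to the solution of \eqref{ibvp} for $\tilde P$ with the same Dirichlet data. The Cauchy data match, so the result is $\tilde u^f$. Therefore $\tilde u^f=u^f$ on $(0,T_0)\times O$. By transposition and time reversal, also $\tilde v^f=v^f$ there.

The function $W(t,t')=\la u^f(t),v^{f'}(t')\ra$ vanishes for $t\le0$ and satisfies
\[
(\partial_t^2-\partial_{t'}^2)W=\la f(t),v^{f'}(t')\ra-\la u^f(t),f'(t')\ra .
\]
For $t,t'<T_0$ the right side is the same for both triples. This gives the Blagoveshchenskii identity
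\begin{equation}\label{blago}
\la u^f(\tau),v^{f'}(\tau)\ra_g=\la\tilde u^f(\tau),\tilde v^{f'}(\tau)\ra_{\tilde g}.
\end{equation}
By continuity it extends to the controls of Lemma \ref{control}(b).

By \eqref{blago} and Lemma \ref{control}(a), the maps $U:u^f(\tau)\mapsto\tilde u^f(\tau)$ and $V:v^f(\tau)\mapsto\tilde v^f(\tau)$ are well defined and have dense range in $L^2(\tilde N(O,\tau))$. By Lemma \ref{control}(b), they are bounded on $L^2(N)$. Identity \eqref{blago} says that $V^tU=I$. So both maps are isomorphisms onto $L^2(\tilde N(O,\tau))$.

By Lemma \ref{control}(a), both map $L^2(N(\Gamma,\ell))$ onto $L^2(\tilde N(\Gamma,\ell))$. Passing to annihilators, we see that $U$ also maps the $L^2$ spaces of the complements onto each other. Hence
\begin{equation}\label{proj}
U\,1_{N(\Gamma,\ell)}=1_{\tilde N(\Gamma,\ell)}\,U,\qquad\ell\le\tau .
\end{equation}
Take $\Gamma=O$ and $\ell<\tau$ with $N(O,\ell)=N$. Then the open set $\{\ell<\dist_{\tilde g}(\cdot,O)<\tau\}$ has measure zero, so it is empty. Since $N$ is connected, $\tilde N(O,\tau)=N$.

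Next let $\Gamma$ be a small ball about $z\in O$. Integrating \eqref{proj} in $\ell$ and shrinking the ball gives $U\rho_zU^{-1}=\tilde\rho_z$, as multiplication operators. By Lemma \ref{separate} and the Stone--Weierstrass theorem, conjugation by $U$ is an automorphism of the algebra $C(N)$. So there is a homeomorphism $\varphi$ of $N$ with $\tilde\rho_z\circ\varphi=\rho_z$ for all $z$, and $(U\phi)\circ\varphi=\kappa\phi$ for some $\kappa$ with $\kappa^{\pm1}\in L^\infty$. Since $\rho_z(z)=0$, $\varphi$ is the identity on $O$. Since $\tilde u^f=u^f$ on $O$, we have $\kappa=1$ there.

Fix $x\in N$. Consider the points $z\in O$ with $0<\dist(x,z)<\tau$ that lie neither in the $g$-cut locus of $x$ nor in the $\tilde g$-cut locus of $\varphi(x)$. They form a non-empty open set. For such $z$, the function $\rho_z$ is regular near $x$, and $\tilde\rho_z$ is regular near $\varphi(x)$. The covectors $d\tilde\rho_z(\varphi(x))$ fill an open subset of the unit cosphere. So $n$ of the functions $\tilde\rho_z$ are coordinates near $\varphi(x)$, and $\varphi$ is regular. Moreover $|d\rho_z|_g=|d\tilde\rho_z|_{\tilde g}=1$, so $d\varphi(x)$ is an isometry.

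Lemma \ref{control}(b) with large $j$ shows that $\kappa=(U1)\circ\varphi$ is regular. Finally, $Pu^f(\tau)=-u^{\partial_t^2f}(\tau)$ when $f$ is supported in $t<\tau$, and likewise for $\tilde P$. By density, $\tilde PU=UP$. This means that $P=\kappa^{-1}(\varphi^*\tilde P)\kappa$.
\end{proof}

\subsection{The linearized problem}

\begin{prop}\label{linunique}
Let $P\in\K$ be regular and $s>n/2$. Let $R$ be supported in $M$, with $\|R\|_{-s}<\infty$. Suppose that
\begin{equation}\label{kernel}
\int_0^{T_0}\la Ru^f(t),v^{f'}(T_0-t)\ra\,dt=0\qquad\text{for all }f,f'\in\mathcal F .
\end{equation}
Then $R=[P,X]$, where $X$ is a first order operator supported in $M$ with coefficients in $H^{-s}(N)$.
\end{prop}

\begin{proof}
Let $\dot u^f$ and $\dot v^f$ vanish for $t<0$ and solve
\[
(\partial_t^2+P)\dot u^f=Ru^f,\qquad(\partial_t^2+P^t)\dot v^f=R^tv^f .
\]
Integration by parts shows that \eqref{kernel} means $\dot u^f=\dot v^f=0$ on $(0,T_0)\times O$. It follows that $\la\dot u^f(t),v^{f'}(t')\ra+\la u^f(t),\dot v^{f'}(t')\ra$ is annihilated by $\partial_t^2-\partial_{t'}^2$ for $t,t'<T_0$. Therefore
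\begin{equation}\label{linblago}
\la\dot u^f(\tau),v^{f'}(\tau)\ra=-\la u^f(\tau),\dot v^{f'}(\tau)\ra .
\end{equation}
As before, \eqref{linblago} and Lemma \ref{control} show that $X:u^f(\tau)\mapsto\dot u^f(\tau)$ and $Y:v^f(\tau)\mapsto\dot v^f(\tau)$ are well defined. They are bounded from $H^{s+2}$ to $H^{1-s}$ and to $H^{-1-s}$ respectively, and $Y=-X^t$. Also $X\phi=0$ in $O$ for every $\phi$. For $f$ supported in $t<\tau$,
\[
XPu^f(\tau)=-\partial_t^2\dot u^f(\tau)=PXu^f(\tau)-Ru^f(\tau).
\]
By density, $R=[P,X]$.

We claim that $X$ is local. Let $\phi$ be smooth and vanish on $N(\Gamma,\ell)$, and let $f'\in C_0^\infty((\tau-\ell,\tau)\times\Gamma)$. Since $R$ is local, finite speed of propagation shows that $\dot v^{f'}(\tau)$ is supported in $N(\Gamma,\ell)$. So $\la X\phi,v^{f'}(\tau)\ra=0$, and $X\phi=0$ on $N(\Gamma,\ell)$ by Lemma \ref{control}(a).

Taking for $\Gamma$ small balls, we see that the Schwartz kernel of $X$ vanishes near $(x,y)$ if $\rho_z(x)<\rho_z(y)$ for some $z\in O$. The same argument for $Y=-X^t$ covers the case $\rho_z(x)>\rho_z(y)$. By Lemma \ref{separate}, the kernel is supported on the diagonal.

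Thus $X$ is a differential operator, of order $j$ bounded in terms of $s$ and $n$. Applying it to smooth functions shows that its coefficients are in $H^{1-s}$ and vanish in $O$. Suppose $j\ge2$. Since $[P,X]$ has order at most $2<j+1$, the principal symbol of $X$ Poisson commutes with $|\xi|_g^2$. It is therefore invariant under the geodesic flow. It vanishes over $O$, so it vanishes everywhere by \eqref{gcc}. Hence $X$ has order at most one.
\end{proof}

\section{Linear stability}

The main result of this section is a Lipschitz estimate for the linearized problem.

\begin{theorem}\label{linear}
There is $s_1$, depending only on $\K$, $T$ and $r$, such that the following holds for $k$ large. If $P\in\K$ is bounded by $A$ in $C^k$, and $R$ is supported in $M$ with $\|R\|_{-1}<\infty$, then
\[
|R|_P:=\inf_{X\in\mathcal X}\|R-[P,X]\|_{-s_1}\le C\,\D_P(R).
\]
If there are no self-intersections, in the sense of Theorem \ref{main}, then $s_1$ depends only on $n$ and $r$.
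\end{theorem}

\subsection{A wave packet norm}

Fix finitely many charts of $N$, indexed by $a$. In each choose a compact set $K_a$ and a cutoff $\chi_a$ equal to $1$ near $K_a$, so that the interiors of the $K_a$ cover $N$. In a chart, the \emph{packet} with scale $h$, center $(x,\xi)$ and profile $\Theta$ is
\[
\Theta_{h,x,\xi}(y)=h^{-n/2}e^{i\xi\cdot(y-x)/h}\,\Theta\big((y-x)/\sqrt h\big).
\]
We measure profiles by the seminorms $p_j(\Theta)=\max_{|\alpha|\le j}\sup_z(1+|z|)^j|\partial^\alpha\Theta(z)|$. Put $G(z)=e^{-|z|^2/2}$. The length $|\xi|$ of a covector at $x$ is taken in the metric $g(x)$.

Let $R'$ be a second order operator on $N$ with $\|R'\|_{-3}<\infty$. In a chart write $R'=\sum_{|\alpha|\le2}\varrho_\alpha D^\alpha$ with $D=-i\partial$, and let $(\cdot,\cdot)$ be the bilinear pairing given by Lebesgue measure. Define the quadratic polynomial
\[
\pi(\zeta)=\pi_{a,h,x,\xi}(\zeta)=\sum_{|\alpha|\le2}h^{-|\alpha|}\,(\varrho_\alpha,\chi_aG_{h,x,\xi})\,\zeta^\alpha ,
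\]
and let $\|\pi\|$ be the largest modulus of its coefficients. For $s\ge n+5$ the quantity
\[
\M=\sup\big\{(h/|\xi|)^s\,\|\pi_{a,h,x,\xi}\|:\ a,\ \ x\in K_a,\ \ \tfrac12\le|\xi|\le2,\ \ 0<h\le1\big\}
\]
is finite. It controls all packets, with a constant that does not depend on $s$.

\begin{lemma}\label{packet}
Let $\psi=\Theta_{h,x,\xi}$ be supported in $\operatorname{supp}\chi_a$, with $x\in K_a$ and $c\le|\xi|\le1/c$. For every $S$ there are $j$, $C$ and $h_0$, depending on $s$ and $S$, such that for $h\le h_0$
\begin{equation}\label{pk}
h^{-|\alpha|}|(\varrho_\alpha,\psi)|\le C_0\,p_{j_0}(\Theta)\,(|\xi|/h)^s\M+C\,p_j(\Theta)\|R'\|_{-S}.
\end{equation}
Here $j_0$ depends only on $n$. Moreover,
\begin{equation}\label{sob}
\|R'\|_{-s-n}\le C(\M+\|R'\|_{-S}).
\end{equation}
\end{lemma}

\begin{proof}
The part of $\psi$ outside a small fixed ball about $x$ contributes only to the last term of \eqref{pk}. Changing the chart, or replacing $(h,\xi)$ by $(h/|\xi|,\xi/|\xi|)$, turns a packet into a packet. The seminorms of the new profile are bounded by higher seminorms of the old one, uniformly in $h$. A change of chart expresses $\varrho_\alpha$ through the coefficients $\varrho_\beta$ with $|\beta|\ge|\alpha|$, which is compatible with the weights $h^{-|\alpha|}$. So we may assume that $|\xi|=1$ and that $\psi$ is supported in a ball of fixed radius about $x$ contained in $K_a$.

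The resolution of the identity by Gaussian coherent states gives
\[
\psi=\iint\beta(x',\xi')\,\chi_aG_{h,x',\xi'}\,dx'd\xi',\qquad\beta(x',\xi')=c_nh^{-n/2}\big(\psi,\overline{G_{h,x',\xi'}}\big).
\]
Put $d=|x'-x|+|\xi'-\xi|$. Rescaling and integrating by parts, we get $|\beta|\le C_i\,p_{i+n+1}(\Theta)\,h^{-n}(1+d/\sqrt h)^{-i}$ for every $i$.

Where $d\le h^{1/4}$ we have $x'\in K_a$ and $|\xi'|^s\le2$, provided $h\le h_0$. There we use the definition of $\M$ and $i=2n+1$. Where $d>h^{1/4}$ we use $\|\chi_aG_{h,x',\xi'}\|_{H^S}\le Ch^{-n/2}((1+|\xi'|)/h)^S$ and a large $i$. This proves \eqref{pk}.

Let $\chi\in C_0^\infty(K_a)$ and let $\xi$ be a Euclidean unit vector. By a partition of unity at scale $\sqrt h$, the function $\chi e^{-i\xi\cdot y/h}$ is a sum of $O(h^{-n/2})$ packets whose profiles are $O(h^{n/2})$ in every seminorm. So \eqref{pk} gives $|\widehat{\chi\varrho_\alpha}(\zeta)|\le C(1+|\zeta|)^s(\M+\|R'\|_{-S})$, and \eqref{sob} follows.
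\end{proof}

\subsection{Pairs of geodesics close to backscattering}

We identify vectors and covectors by $g$. Let $x\in K_a$ and $\frac12\le|\xi|\le2$. Given $\omega\perp\xi$ and a sign $\varsigma$, put
\[
\xi_1=\tfrac12\xi+\omega,\qquad\xi_2=\tfrac12\xi-\omega,\qquad\lambda=|\xi_1|=|\xi_2| .
\]
Let $\gamma_1,\gamma_2$ be the unit speed geodesics with $\gamma_1(0)=\gamma_2(0)=x$, $\lambda\dot\gamma_1(0)=\varsigma\xi_1$ and $\lambda\dot\gamma_2(0)=-\varsigma\xi_2$. Put $d(t)=\dist(\gamma_1(t),\gamma_2(t))$. Velocities at nearby points are compared by parallel transport.

\begin{lemma}\label{geo}
There is $c>0$ such that, for every metric in $\K$ and all $a,x,\xi$ as above, one can choose $\varsigma$ and $c\le t_1<t_0<\tau$ so that the following hold for $|\omega|\le c$.
\begin{enumerate}
\item[(i)] The points $\gamma_1(-t_0)$ and $\gamma_2(t_0)$ are at distance at least $c$ from $M$, and $d(\pm t_0)\ge c$.
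\item[(ii)] For $|t|\le t_1$ we have $d(t)\ge|t|$, and $\chi_a=1$ within distance $c$ of $\gamma_1(t)$ and $\gamma_2(t)$.
\item[(iii)] If $t_1\le|t|\le t_0$ and $d(t)\le c$, then $c\le\lambda|\dot\gamma_1(t)-\dot\gamma_2(t)|\le(1-c)|\xi|$.
\end{enumerate}
If there are no self-intersections, we may also require $d(t)>c$ for $t_1\le|t|\le t_0$.
\end{lemma}

\begin{proof}
Property (ii) holds for small $t_1$ and $\omega$, because the initial relative speed is close to $2$. By compactness and continuity, it is enough to prove (i) and (iii) for a single $(g,x,\xi)$ and $\omega=0$. Then $\lambda=|\xi|/2$, $\gamma_1(t)=\gamma(\varsigma t)$ and $\gamma_2(t)=\gamma(-\varsigma t)$, where $\gamma$ is the geodesic from $x$ in the direction $\xi$.

Call $t$ a meeting time if $\gamma(t)=\gamma(-t)$. At such a time $\dot\gamma(t)\ne-\dot\gamma(-t)$. Otherwise $\gamma(t+t')=\gamma(-t-t')$ for all $t'$, which would force $\dot\gamma(0)=0$. So meeting times are isolated.

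Let $t_*=\inf\{|t|:\gamma(t)\in O\}$. By \eqref{gcc}, $t_*<\tau$. If $\gamma$ is periodic with least period $p$, then also $t_*<p/2$, because $O$ is open. Choose $\varsigma$ and $0<t_0<\tau$ so that $\gamma(-\varsigma t_0)\in O$, $t_0$ is not a meeting time, and $t_0<p/2$ in the periodic case. This gives (i).

At a meeting time $0<t\le t_0$ we have $\dot\gamma(t)\ne\dot\gamma(-t)$, since otherwise $2t<p$ would be a period. Thus $0<|\dot\gamma(t)+\dot\gamma(-t)|<2$, which gives (iii).

If $t_*>0$, then $\gamma([-t_*,t_*])\subset M$. So in the absence of self-intersections there is no meeting time in $(0,t_*]$. We then take $t_0$ close to $t_*$.
\end{proof}

\subsection{The high frequency estimate}

\begin{prop}\label{high}
There is $s_1$, with the dependence stated in Theorem \ref{linear}, such that for every $S$, and for $k$ large,
\[
|R|_P\le C\big(\D_P(R)+\|R\|_{-S}\big)
\]
for all $P$ and $R$ as in that theorem.
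\end{prop}

\begin{proof}
Put $E=\D_P(R)+\|R\|_{-S}$. Let $s\ge2\sigma+n$; it will be fixed in Step 4.

\medskip\noindent\emph{Step 1: a gauge on $N$.}
The operator $\mathcal A=-\dv\ds$ on vector fields is elliptic and non-negative. For a large integer $J$ put
\[
w=-\frac12\sum_{j=1}^J(1+\mathcal A)^{-j}\dv R_2,\qquad\vartheta=\frac12\sum_{j=1}^J(1-\Delta_g)^{-j}\dv(R_1-\mathcal L_1w).
\]
Let $X=w\cdot\nabla+\vartheta$ and $R'=R-[P,X]$. By \eqref{comm},
\[
\dv R'_2=(1+\mathcal A)^{-J}\dv R_2,\qquad\dv R'_1=(1-\Delta_g)^{-J}\dv(R_1-\mathcal L_1w).
\]
Hence $\|R'\|_{-3}<\infty$, and
\begin{equation}\label{gfix}
\|\dv R'_2\|_{L^2}+\|\dv R'_1\|_{L^2}+\|w\|_{H^{-S}}+\|\vartheta\|_{H^{-S}}+\|R'\|_{-S-2}\le CE .
\end{equation}

Let $\pi$ and $\M$ be associated with $R'$. We apply Lemma \ref{packet} with $S+2$ in place of $S$. Fix $a,x,\xi$ and a small $h$, and put $W=(|\xi|/h)^s$. We call a term \emph{negligible} if it is bounded by $CW(\sqrt h\,\M+E)$.

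Pair $\dv R'_2$ and $\dv R_1'$ with $\chi_aG_{h,x,\xi}$ and integrate by parts. We have
\[
h\partial_j(\chi_aG_{h,x,\xi})=i\xi_j\chi_aG_{h,x,\xi}+\sqrt h\cdot(\text{a packet with bounded profile}),
\]
and the terms containing Christoffel symbols gain a factor $h$. So \eqref{pk} and \eqref{gfix} show that
\begin{equation}\label{normal}
\text{the coefficients of the polynomial }\ \xi\cdot\partial_\zeta\pi(\zeta)\ \text{ are negligible.}
\end{equation}

\medskip\noindent\emph{Step 2: two Gaussian beams.}
Take $|\omega|\le c$ and the geodesics of Lemma \ref{geo}. Let $Z_1,Z_2$ be bounded complex symmetric matrices with $\im Z_j\ge\frac14I$. The Gaussian beam construction \cite{Ra,KKL} gives, for any $l$, functions
\[
u=e^{i\Psi_1/h}a_1,\qquad v=e^{i\Psi_2/h}a_2\qquad\text{on }[-t_0,t_0]\times N
\]
with the following properties.
\begin{itemize}
\item They are supported in thin tubes about the rays $(t,\gamma_1(t))$ and $(t,\gamma_2(t))$. The functions $(\partial_t^2+P)u$ and $(\partial_t^2+P^t)v$ are $O(h^l)$ in $C^l$.
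\item The equations $\partial_t\Psi_1=-\varsigma|d_y\Psi_1|$ and $\partial_t\Psi_2=\varsigma|d_y\Psi_2|$ hold to high order on the rays. On the rays, $\Psi_j=0$, $d_y\Psi_1=\varsigma\lambda\dot\gamma_1$ and $d_y\Psi_2=-\varsigma\lambda\dot\gamma_2$. In the tubes, $\im\Psi_j\ge c\dist(y,\gamma_j(t))^2$.
\item $\Psi_j(0,y)=\xi_j\cdot(y-x)+\frac12Z_j(y-x)\cdot(y-x)$ and $a_j(0,x)=1+O(h)$.
\end{itemize}
For fixed $t$ and $|\alpha|\le2$, the functions $h^{-n/2}(hD)^\alpha u$ and $h^{-n/2}v$ are packets. Their profiles equal Gaussians up to $O(\sqrt h)$ in each seminorm. These Gaussians are determined by the Riccati equation and the first transport equation, which involve at most two derivatives of the triple. So for small $h$ the seminorms $p_{j_0+2}$ of the profiles are bounded by $C_0$, and the higher ones by $C$.

We choose $Z_1=\frac i2I+Z$ and $Z_2=\frac i2I-Z$. Let $\Psi=\Psi_1+\Psi_2$. At $(0,x)$, the eikonal equations give $\partial_t\Psi=0$ and
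\[
\partial_y\partial_t\Psi=-Z(\dot\gamma_1-\dot\gamma_2)-\tfrac i2(\dot\gamma_1+\dot\gamma_2)+\varsigma\,\partial_y\big(|\xi_2|_{g(y)}-|\xi_1|_{g(y)}\big).
\]
The last two terms are $O(|\omega|)$, while $|\dot\gamma_1-\dot\gamma_2|$ is close to $2$. So there is a symmetric matrix $Z=O(|\omega|)$ for which $\partial_y\partial_t\Psi(0,x)=0$. After decreasing $c$ we have $\im Z_j\ge\frac14I$, and
\begin{equation}\label{phase}
\Psi=\xi\cdot(y-x)+\tfrac i2|y-x|^2+\tfrac12\beta t^2+O\big((|t|+|y-x|)^3\big),\qquad\im\beta\ge c,\quad|\beta|\le C_0 .
\end{equation}

We now estimate the interaction of the two beams by the data. By Lemma \ref{geo}(i), $u$ vanishes near $M$ when $t$ is near $-t_0$. Let $\chi(t)$ vanish near $-t_0$, with $\chi=1$ whenever the support of $u(t)$ comes near $M$. Subtract from $\chi u$ the solution on $N$ with source $\chi(\partial_t^2+P)u$ and zero Cauchy data at $-t_0$. The result solves the homogeneous equation in $M$ and vanishes near $t=-t_0$. Its $C^\sigma$ norm is $O(h^{-\sigma})$. Near $M$ it differs from $u$ by $O(h^{l'})$ in $C^{l'}$, with $l'$ as large as we wish. Treat $v$ in the same way at $t=t_0$. This gives
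\[
\Big|\int_{-t_0}^{t_0}\la Ru,v\ra\,dt\Big|\le Ch^{-2\sigma}\D_P(R)+C\|R\|_{-S}.
\]
By Lemma \ref{geo}(i), $u$ and $v$ have disjoint supports at $t=\pm t_0$. So \eqref{parts} and \eqref{gfix} give $|\int\la[P,X]u,v\ra\,dt|\le CE$. Since $s\ge2\sigma+n$, we conclude that
\begin{equation}\label{data}
h^{-(n+1)/2}\int_{-t_0}^{t_0}\la R'u,v\ra\,dt\quad\text{is negligible.}
\end{equation}

\medskip\noindent\emph{Step 3: the meetings of the beams.}
For $|t|\le t_1$, Lemma \ref{geo}(ii) gives $\im\Psi\ge c(t^2+|y-x|^2)$ on the support of $uv$. Substitute $y=x+\sqrt h\,z$ and $t=\sqrt h\,t'$, and use \eqref{phase}. We find that
\[
h^{-(n+1)/2}\int_{-t_1}^{t_1}(hD)^\alpha u\cdot v\,\sqrt{\det g}\;dt
\]
is a packet with center $(x,\xi)$ and profile $\beta_0\,\xi_1^\alpha G+O(\sqrt h)$. Here $\beta_0=\sqrt{\det g(x)}\int e^{i\beta t'^2/2}dt'$, so $|\beta_0|\ge c$. By \eqref{pk}, the part $|t|\le t_1$ of \eqref{data} equals $\beta_0\,\pi(\xi_1)$ up to a negligible term.

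Now let $t_1\le|t|\le t_0$. The times with $d(t)>h^{1/4}$ give a negligible contribution, by the Gaussian decay of the beams. At the remaining times, work in a chart $a'$ with $\gamma_1(t)\in K_{a'}$. There $h^{-n/2}(hD)^\alpha u\cdot v\sqrt{\det g}$ is a packet centered at $\gamma_1(t)$, with covector $\xi'=\varsigma\lambda(\dot\gamma_1-\dot\gamma_2)+O(h^{1/4})$. By Lemma \ref{geo}(iii), after decreasing $c$,
\[
c\le|\xi'|\le(1-c)|\xi| .
\]
Its profile is a product of two profiles whose centers are at distance comparable to $d(t)/\sqrt h$. So its seminorm $p_{j_0}$ is at most $C_0(1+d(t)/\sqrt h)^{-2}$. The same bound holds for the higher seminorms, with $C$ in place of $C_0$.

By Lemma \ref{geo}(iii), the relative speed of the two geodesics is bounded below when they are close. Hence the set of these times with $d(t)\le\epsilon$ has measure at most $C_0\epsilon$, and
\[
\int(1+d(t)/\sqrt h)^{-2}dt\le C_0\sqrt h .
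\]
By \eqref{pk}, this part of \eqref{data} is at most $C_0(1-c)^sW\M$ plus a negligible term. We have proved that
\begin{equation}\label{tangent}
|\pi(\tfrac12\xi+\omega)|\le C_0(1-c)^sW\M+CW(\sqrt h\,\M+E),\qquad\omega\perp\xi,\ \ |\omega|\le c .
\end{equation}
If there are no self-intersections, the first term on the right is absent.

\medskip\noindent\emph{Step 4: absorption.}
A quadratic polynomial is determined by its derivative in the direction $\xi$ and by its values on a disc in a hyperplane transversal to $\xi$. So \eqref{normal} and \eqref{tangent} give
\[
W^{-1}\|\pi\|\le\big(C_0(1-c)^s+C\sqrt h\big)\M+CE
\]
for small $h$. The constants $C_0$ and $c$ depend neither on $s$ nor on $S,k,A$. Fix $s\ge2\sigma+n$ with $C_0(1-c)^s\le\frac14$. If there are no self-intersections, take $s=2\sigma+n$.

Then choose $h_0$ so small that all the preceding estimates hold for $h\le h_0$ and $C\sqrt{h_0}\le\frac14$. For $h\ge h_0$ we have $W^{-1}\|\pi\|\le CE$ by \eqref{gfix}. Taking the supremum gives $\M\le\frac12\M+CE$. Since $\M$ is finite, \eqref{sob} yields
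\[
\|R-[P,X]\|_{-s'}\le CE,\qquad s'=s+n .
\]

\medskip\noindent\emph{Step 5: moving the gauge into $M$.}
Let $H^j(O)$ be the space of restrictions to $O$ of elements of $H^j(N)$. Ne\v cas' inequality \cite{AmG} states that, for every $j\in\mathbb Z$,
\[
\|F\|_{H^j(O)}\le C\big(\|\nabla F\|_{H^{j-1}(O)}+\|F\|_{H^{j-1}(O)}\big).
\]
Modulo lower order terms, the second derivatives of $w$ are linear combinations of the first derivatives of $\ds w$. So the same inequality holds for $w$ with $\ds w$ in place of $\nabla w$; this is Korn's inequality.

In $O$ we have $R=0$, so the coefficients \eqref{comm} are bounded by $CE$ in $H^{-s'}(O)$. Iterating the two inequalities, starting from \eqref{gfix}, gives first $\|w\|_{H^{-s'}(O)}\le CE$ and then $\|\vartheta\|_{H^{-s'-2}(O)}\le CE$.

Choose $X_1$ equal to $X$ in $O$, with coefficients bounded by $CE$ in $H^{-s'-2}(N)$. Then $X-X_1$ is supported in $M$, so it is a limit in $H^{-s'-2}(N)$ of elements of $\mathcal X$. Moreover $\|R-[P,X-X_1]\|_{-s'-4}\le CE$. This proves the proposition with $s_1=s'+4$.
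\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Suppose the estimate fails. Then there are $P_j\in\K$, bounded in $C^k$, and operators $R_j$ with $|R_j|_{P_j}=1$ and $\D_{P_j}(R_j)\to0$. Subtracting commutators with elements of $\mathcal X$, we may assume $\|R_j\|_{-s_1}\le2$. Pass to a subsequence so that $P_j\to P\in\K$ in $C^{k-1}$ and $\|R_j-R\|_{-s_1-1}\to0$, where $R$ is supported in $M$ and $\|R\|_{-s_1}<\infty$.

For $f,f'\in\mathcal F$, the solutions $u_j^f(t)$ and $v_j^{f'}(T_0-t)$ for $P_j$ are, up to bounded factors, admissible in the definition of $\D_{P_j}$. They converge in $C^l$ for a large $l$. Hence $R$ satisfies \eqref{kernel}. By Proposition \ref{linunique}, $R=[P,X]$ with $X$ supported in $M$ and with coefficients in $H^{-s_1}$.

Given $\epsilon>0$, choose $X'\in\mathcal X$ with $\|R-[P,X']\|_{-s_1-2}<\epsilon$. Apply Proposition \ref{high} with $S=s_1+2$ to $R_j-[P_j,X']$, and let $j\to\infty$. We obtain $1\le C\epsilon$, which is false for small $\epsilon$.
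\end{proof}

\section{Nonlinear stability}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\mu>1/2$. Suppose that the theorem fails for some $A$. Then there are pairs $P_j,\tilde P_j$ satisfying the hypotheses such that
\begin{equation}\label{contra}
\|P_j-(\tilde P_j)_*\|_{C^m}>j\,\delta_j^\mu,\qquad\delta_j=\|\Lambda_{P_j}-\Lambda_{\tilde P_j}\|_r,
\end{equation}
for every gauge transformation. In particular $\delta_j\to0$.

\medskip\noindent\emph{(a) Choice of gauge.}
Along a subsequence, $P_j\to P_\infty\in\K$ and $\tilde P_j\to\tilde P_\infty$ in $C^{k-1}$. The two limits have the same DN map. Apply to every $\tilde P_j$ the gauge transformation of Proposition \ref{unique}. Then both sequences converge to $P_\infty$ in $C^l$, with $l$ as large as we wish. From now on $j$ is large and we omit it.

Next we pass to the solenoidal gauge, as in \cite{CDS}. Let $\exp$ be the exponential map of a fixed smooth metric on $N$. For a vector field $y$ on $M$ that is small in $C^1$ and vanishes on $\partial M$, the map $\varphi_y(x)=\exp_xy(x)$ is a diffeomorphism of $M$ fixing the boundary. The map
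\[
(y,g,\tilde g)\mapsto\dv_g(\varphi_y^*\tilde g),\qquad C^{l-4,\alpha}\times C^l\times C^l\to C^{l-6,\alpha},
\]
is $C^1$ and vanishes at $(0,g_\infty,g_\infty)$. Its derivative in $y$ at that point is $2\dv\ds$ with Dirichlet conditions, which is invertible \cite[Ch.~3]{Sh}. By the implicit function theorem, there is $y$, tending to zero with $j$, such that $\dv_g(\varphi_y^*\tilde g)=0$. Then solve $\Delta_g\theta=\dv_g(\varphi_y^*\tilde b-b)$ with $\theta|_{\partial M}=0$, and take $\kappa=e^{i\theta}$.

After this transformation the triples are still bounded in a high norm, and
\begin{equation}\label{sol}
\dv_g(\tilde g-g)=0,\qquad\dv_g(\tilde b-b)=0\quad\text{in }M,\qquad\eta:=\|P-\tilde P\|_{C^m}\to0 .
\end{equation}
Put $E=\delta+\eta^2$, and let $R$ be the operator \eqref{R}. By Lemma \ref{green} and Theorem \ref{linear}, there is $X=w\cdot\nabla+\vartheta\in\mathcal X$ with
\begin{equation}\label{key}
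\|R-[P,X]\|_{-s_1}\le CE .
\end{equation}
We write $Q\prec E$ if, for any given $\epsilon>0$, we have $Q\le CE^{1-\epsilon}$ once $k$ is large enough. We use the following consequence of interpolation. If $F$ is bounded in a high norm on $M$, $Q\prec E$, and $\|F\|_{L^2}^2\le Q\|F\|_{H^{s_1+4}}$, then $\|F\|_{C^m}\prec E$.

\medskip\noindent\emph{(b) The metric.}
We have $R_2=1_M(\tilde g^{-1}-g^{-1})=-1_M(\tilde g-g)+O(\eta^2)$, with indices raised by $g$. By \eqref{comm} and \eqref{key},
\[
\|1_M(\tilde g-g)+2\ds w\|_{H^{-s_1}(N)}\le CE .
\]
Pair this with an extension of $\tilde g-g$ to $N$. The term containing $w$ vanishes by \eqref{sol}. So $\|\tilde g-g\|_{L^2}^2\le CE\|\tilde g-g\|_{H^{s_1}}$, and $\|\tilde g-g\|_{C^m}\prec E$.

Consequently $\|\ds w\|_{H^{-s_1}(N)}\prec E$. Given a smooth vector field $\psi$, solve $\dv\ds y=\psi$ in $M$ with $y|_{\partial M}=0$. Then $\int w\cdot\psi=-\int\ds w\cdot\ds y$, and elliptic regularity gives $\|w\|_{H^{-s_1}(N)}\prec E$.

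\medskip\noindent\emph{(c) The covector field.}
By \eqref{R}, $R_1$ equals $2i\,1_M(\tilde b-b)$ up to terms bounded in $H^{-1}(N)$ by $C\|\tilde g-g\|_{C^1}$. These terms include the boundary terms. By \eqref{comm}, \eqref{key} and (b),
\[
\|i\,1_M(\tilde b-b)+\nabla\vartheta\|_{H^{-s_1-2}(N)}\prec E .
\]
Pair this with an extension of the complex conjugate of $\tilde b-b$. The term containing $\vartheta$ vanishes by \eqref{sol}, so $\|\tilde b-b\|_{C^m}\prec E$. Arguing as for $w$, with $\Delta_g$ in place of $\dv\ds$, we get $\|\vartheta\|_{H^{-s_1-2}(N)}\prec E$.

\medskip\noindent\emph{(d) The potential.}
The coefficient $R_0$ equals $1_M(\tilde q-q)$ up to terms bounded in $H^{-1}(N)$ by $C(\|\tilde g-g\|_{C^1}+\|\tilde b-b\|_{C^1})$. By \eqref{comm}, \eqref{key}, (b) and (c), we have $\|1_M(\tilde q-q)\|_{H^{-s_1-4}(N)}\prec E$. Hence $\|\tilde q-q\|_{C^m}\prec E$.

\medskip
Altogether, $\eta\le C(\delta+\eta^2)^\mu\le C\delta^\mu+C\eta^{2\mu}$. Since $2\mu>1$ and $\eta\to0$, this gives $\eta\le C\delta^\mu$, which contradicts \eqref{contra}.

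If $g=\tilde g$, run the same argument allowing only $\varphi=\mathrm{Id}$ in \eqref{contra}. The diffeomorphism given by Proposition \ref{unique} is then an isometry of $(M,g_\infty)$ fixing the boundary, so it is the identity, and $y=0$ in (a). Finally, $k$ depends on $\K$ only through $s_1$. This gives the last assertion of the theorem.
\end{proof}

\section{Sharpness}\label{s:sharp}

We write $\Lambda_q$ for the DN map of $(g,0,q)$ and compare it with $\Lambda_0$. The quantity $\|q\|_{C^0}$ is gauge invariant. We use two estimates from \cite{LLT}. First, Dirichlet data in $H^1_0(\Sigma)$ or $L^2(\Sigma)$ produce solutions in $C([0,T];H^1)$ or $C([0,T];L^2)$, respectively. Second, a source in $L^1((0,T);L^2)$, with zero Dirichlet data, produces a normal derivative in $L^2(\Sigma)$.

\begin{proof}[Proof of Theorem \ref{sharp}]
(a) In an interior chart let $q_j(x)=j^{-k}\chi(jx)$, where $\chi\in C_0^\infty$ and $\max|\chi|=1$. These potentials are bounded in $C^k$, and $\|q_j\|_{C^0}=j^{-k}$. Since $\|q_ju\|_{L^2}\le C\|q_j\|_{L^{n+1}}\|u\|_{H^1}$, we have $\|\Lambda_{q_j}-\Lambda_0\|_*\le Cj^{-k-n/(n+1)}$.

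(b) In the unit ball $L(g)=2$. By finite speed of propagation, a potential supported in $|x|<1-T/2$ does not affect the DN map.

(c) Let $M=[-3,3]\times(\R/2\pi\mathbb Z)$ and $g=dx^2+a(x)^2dy^2$. Here $a>0$ is smooth and even, $a=1$ for $|x|\le1$, $a=1/20$ for $3/2\le|x|\le5/2$, and $a'(3)>0$. The last condition makes the boundary strictly convex. Let
\[
q_j=j^{-k}\chi(x)e^{ij(x+y)},\qquad\chi\in C_0^\infty(-1,1),\quad\max|\chi|=1 .
\]
These potentials are bounded in $C^k$, and $\|q_j\|_{C^0}=j^{-k}$. We show that $\|\Lambda_{q_j}-\Lambda_0\|_*=O(j^{-\infty})$.

Take the Fourier--Laplace transform in $t$, with dual variable $z$ on the line $\im z=1$. Let $P_\ell=-a^{-1}\partial_xa\partial_x+\ell^2a^{-2}$. Its Dirichlet resolvent at $z^2$ has norm at most $1$ on $L^2(a\,dx)$. For boundary values $f_\pm e^{i\ell y}$ with $|f_\pm|\le1$, the solution is $\sum_{p\ge0}u_p(x)e^{i(\ell+pj)y}$, where
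\[
(P_\ell-z^2)u_0=0,\qquad u_p=-(P_{\ell+pj}-z^2)^{-1}\big(j^{-k}\chi e^{ijx}u_{p-1}\big).
\]
The term $u_0$ is the solution for $q=0$. Put $Y=|z|+|\ell|+j$. Then $\|u_p\|_{L^2}\le CY^2j^{-kp}$ and $\|u_p\|_{H^2}\le C(1+p)^2Y^4j^{-kp}$. We claim that, for each fixed $p\ge1$,
\begin{equation}\label{claim}
u_p'(\pm3)=O(Y^{C_1}j^{-\infty}),
\end{equation}
where $C_1$ is an absolute constant. Let $\ell_*=\max(|\ell|,|\ell+pj|)$, so that $\ell_*\ge pj/2$.

Suppose first that $|z|\le10\ell_*$. Let $u$ be $u_0$ if $\ell_*=|\ell|$, and $u_p$ otherwise. On $3/2\le|x|\le5/2$ it solves $u''=(400\ell_*^2-z^2)u$, and the real part of the coefficient is at least $300\ell_*^2$. So $u$ and $u'$ are $O(Y^{C_1}e^{-\ell_*})$ near $|x|=2$. Cut $u$ off there and apply the resolvent bound. In the first case we find that $u_0$ is exponentially small on $[-1,1]$. In the second case we find that $u_p$ is exponentially small near $x=\pm3$. Either way, \eqref{claim} follows.

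Suppose next that $|z|>10\ell_*$. Let $\lambda^2=z^2-\ell^2$. Then $0.9|z|\le|\lambda|\le1.1|z|$, and $\im\lambda$ is bounded. On $[-1,1]$ we have $u_0=\sum_\pm c_\pm e^{\pm i\lambda x}$ with $c_\pm=O(Y^2)$. For $1\le p'\le p$, $\xi=\pm\lambda+p'j$ and $\phi\in C_0^\infty(-1,1)$,
\[
(P_{\ell+p'j}-z^2)(e^{i\xi x}\phi)=e^{i\xi x}\big(\beta\phi-2i\xi\phi'-\phi''\big),\qquad\beta=2p'j(\pm\lambda+\ell+p'j).
\]
Here $|\beta|\ge j|z|$ and $|\xi|\le2|z|$. So a finite Neumann series solves $\beta\phi-2i\xi\phi'-\phi''=\psi$ within $C_0^\infty(-1,1)$, up to any given power of $1/j$. By induction on $p'$,
\[
u_{p'}=\sum_\pm c_\pm e^{i(\pm\lambda+p'j)x}\phi_{p',\pm}
\]
with $\phi_{p',\pm}$ bounded in $C_0^\infty(-1,1)$, up to an error in $H^2$ bounded by $Y^{C_1}$ times any given power of $1/j$. This proves \eqref{claim}.

Now sum over $p$, using the bound on $\|u_p\|_{H^2}$ for the tail, and apply Plancherel's theorem in $t$ and $y$. For some fixed $r_0$, the norm of $\Lambda_{q_j}-\Lambda_0$ from $H_0^{r_0}(\Sigma)$ to $L^2(\Sigma)$ is $O(j^{-\infty})$. By \cite{LLT}, these operators are uniformly bounded on $L^2(\Sigma)$. Interpolation shows that their norm from $H_0^1(\Sigma)$ to $L^2(\Sigma)$ is $O(j^{-\infty})$.
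\end{proof}

\end{document}
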